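\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[mathscr]{eucal}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\Mb}{\overline{\mathscr{M}}}
\newcommand{\sq}{\mathsf{q}}
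\newcommand{\ep}{\varepsilon}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\dl}{\langle\!\langle}
\newcommand{\dr}{\rangle\!\rangle}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\wt}{wt}
\numberwithin{equation}{section}

\title[The Feynman rule for algebraic cycles]{The Feynman rule for Gromov-Witten cycles of one-parameter Calabi-Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We lift the Feynman rule of Bershadsky-Cecotti-Ooguri-Vafa from numbers to algebraic cycles for $Z_6\subset\P(1,1,1,1,2)$, $Z_8\subset\P(1,1,1,1,4)$, $Z_{10}\subset\P(1,1,1,2,5)$, and the quintic $Z_5$. The rule holds in the Chow groups of $\Mb_{g,n}\times Z_k^n$, including the components along the primitive motive of $Z_k$, and taking degrees returns the known rule. We also show that the Gromov-Witten cycles of all degrees $d$ are generated by those with $kd\le 2g-2+n$, and we extend Voisin's decomposition of the small diagonal from lines to rational curves of every degree.
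\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Historical overview}

Bershadsky-Cecotti-Ooguri-Vafa~\cite{bcov} predicted that a certain sum over stable graphs, built from the Gromov-Witten potentials of a Calabi-Yau threefold, is a rational function of bounded degree on the mirror moduli space. Yamaguchi-Yau~\cite{yy} and Huang-Klemm-Quackenbush~\cite{hkq} made this explicit for one-parameter models. For the four smooth hypersurfaces in weighted $\P^4$, much of the picture has been proved:
\begin{itemize}
\item Chang-Guo-Li~\cite{nmsp2,nmsp3} proved the Feynman rule for the quintic using Mixed-Spin-P (MSP) fields. See also the approach of Guo-Janda-Ruan~\cite{gjr1}.
\item Lei~\cite{lei1,lei2} proved it for $Z_6$, $Z_8$, and $Z_{10}$.
\item Chang-Guo-You-Zhang~\cite{cgyz} proved the conifold gap for all four targets. The behavior at the orbifold point is the subject of the all-genus Landau-Ginzburg/Calabi-Yau correspondences in~\cite{gjr2,lgcy}.
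\end{itemize}

These are all statements about numbers. The virtual class is an algebraic cycle, and it has an image in $\CH_n(\Mb_{g,n}\times Z^n)$, which one may picture as the sum of $C^n$ over the curves $C\subset Z$ being counted. Such Chow groups are large. For instance, the rational curves on a very general quintic span an infinite-dimensional subspace of $\CH_1$~\cite{clemens}. The closest results on these cycles that we know are the following:
\begin{itemize}
\item Voisin~\cite{voisin} related the sum of $C^3$ over the \emph{lines} of a Calabi-Yau hypersurface in projective space to the small diagonal. Fu~\cite{fu} extended this to complete intersections.
\item Maulik-Ranganathan~\cite{mr} showed that Gromov-Witten cycles in $\CH_*(\Mb_{g,n})$, with restricted insertions, are tautological for many toric complete intersections. There the factors of $Z$ are integrated out.
\end{itemize}
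We prove that the Feynman rule holds for the cycles themselves, with any number of factors of $Z$ retained.

\subsection{Setup and past work}

We mostly follow the notation of~\cite{lei2}. Let $\ba$ be $(1^5)$, $(1^4,2)$, $(1^4,4)$, or $(1^3,2,5)$, let $k=\sum a_i$, and let $Z=\{F=0\}\subset\P(\ba)$ be any quasi-smooth hypersurface of degree $k$. It misses the orbifold points. Put $p_k=\int_ZH^3$, $r=k^k/\prod a_i^{a_i}$, $D=q\frac{d}{dq}$, and
\[ I(q,z)=\sum_{d\ge0}q^d\frac{\prod_{m=1}^{kd}(kH+mz)}{\prod_i\prod_{m=1}^{a_id}(a_iH+mz)}=I_0+I_1\frac Hz+\cdots. \]
The Picard-Fuchs operator is $D^4-rq\prod_{i=1}^4(D+\sigma_i)$, where
\[ \textstyle\prod_i(x+\sigma_i)=x^4+2x^3+(1+r_0)x^2+r_0x+r_1 \]
for rational constants $r_0,r_1$. Set $Q=qe^{I_1/I_0}$, $I_{11}=D\log Q$, and
\[ A=\frac{DI_{11}}{I_{11}},\qquad B_m=\frac{D^mI_0}{I_0},\qquad B=B_1,\qquad Y=\frac1{1-rq},\qquad X=1-Y. \]
The span $\sH_Z$ of the powers of $H$ has the basis
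\[ \varphi_0=I_0,\qquad\varphi_1=I_0I_{11}H,\qquad\varphi_2=\frac{Y}{I_0I_{11}}H^2,\qquad\varphi_3=\frac Y{I_0}H^3, \]
with pairing $(\varphi_i,\varphi_j)=p_kY\delta_{i+j,3}$. The genus zero mirror theorem says that the $J$-function of $Z$ at the mirror point is $zI/I_0$, and that quantum multiplication by $I_{11}H$ sends $\varphi_j$ to $\varphi_{j+1}$, where $\varphi_4=0$.

In this basis, define
\[ M(e_1,e_2,e_3,e_4)=\begin{pmatrix}1&-ze_1&-z^2e_3&z^3(e_1e_3+e_4)\\&1&-ze_2&z^2(e_1e_2+e_3)\\&&1&-ze_1\\&&&1\end{pmatrix}. \]
A \emph{gauge} is a tuple $\G=(c_{11},c_{12},c_2,c_3)$ of elements of $\Q[X]$ of degrees at most $1,1,2,3$. The A-model $R$-matrices of~\cite{nmsp3,lei2} are given by
\begin{align*}
R^{\bA}(z)^{-1}&=M\bigl(B,\ A+2B,\ -B_2,\ -B_3+(B-X)B_2-r_0BX\bigr),\\
R^{\bA,\G}(z)^{-1}&=R^{\bA}(z)^{-1}M(\G).
\end{align*}
The main theorem of~\cite{lei2} states that the numerical graph sum for $R^{\bA,\G}$, with $n$ legs carrying $\psi_1^{b_1},\dots,\psi_n^{b_n}$, is a polynomial in $X$ of degree at most $3g-3+n-\sum b_i$. The B-model form of the rule is deduced there from this A-model form, since the two graph sums differ by an explicit constant.

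\subsection{Feynman rule}

The primitive motive of $Z$ is cut out by the projector
\[ \pi=[\Delta_Z]-\frac1{p_k}\sum_{i=0}^3H^i\times H^{3-i}\in\CH_3(Z\times Z). \]
For $\gamma_1,\dots,\gamma_n\in\sH_Z$ and $2g-2+n+\ell>0$, define the \emph{Gromov-Witten cycle}
\[ \mathsf C_{g,\ell,d}(\gamma_1,\dots,\gamma_n)=\pi^{\otimes\ell}(\st,\ev_{n+1},\dots,\ev_{n+\ell})_*\Bigl(\prod_{i=1}^n\ev_i^*\gamma_i\cap[\Mb_{g,n+\ell}(Z,d)]^{\vir}\Bigr) \]
in $\CH_*(\Mb_{g,n+\ell}\times Z^\ell)$. We call the last $\ell$ markings \emph{primitive}. By the formula for $\pi$, these cycles together determine the pushforwards of the virtual classes to $\Mb_{g,n}\times Z^n$. Put
\[ \Omega^Z_{g,\ell}(\gamma_1,\dots,\gamma_n)=I_0^{2-2g-n-\ell}\sum_{d\ge0}Q^d\,\mathsf C_{g,\ell,d}(\gamma_1,\dots,\gamma_n). \]

\begin{defn}
For $\mm\in\{0,1,2,3\}^n$, define
\[ \ff^{\G}_{g,\mm,\ell}=\sum_\Gamma\frac{1}{|\Aut\Gamma|}\,\xi_{\Gamma*}\operatorname{Cont}_\Gamma\ \in\ \CH_{n+\ell-|\mm|}(\Mb_{g,n+\ell}\times Z^\ell)[[q]]. \]
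The sum is over stable graphs of genus $g$ with $n+\ell$ legs, $\xi_\Gamma$ is the gluing map, and $\operatorname{Cont}_\Gamma$ is the exterior product obtained from the following assignments:
\begin{itemize}
\item The leg $i\le n$ carries $R^{\bA,\G}(\psi)^{-1}\varphi_{m_i}$, and the other legs are primitive markings;
\item An edge carries
\[ \sum_{i=0}^3\frac{\varphi_i\otimes\varphi_{3-i}-R^{\bA,\G}(\psi)^{-1}\varphi_i\otimes R^{\bA,\G}(\psi')^{-1}\varphi_{3-i}}{\psi+\psi'}; \]
\item A vertex $v$ with $\ell_v$ primitive markings carries $(p_kY)^{g_v-1}\Omega^Z_{g_v,\ell_v}$.
\end{itemize}
\end{defn}

Our main result is the following.

\begin{thm}\label{thm:main}
For every gauge $\G$ and all $g,\mm,\ell$ with $2g-2+n+\ell>0$, there are classes $c_j\in\CH_{n+\ell-|\mm|}(\Mb_{g,n+\ell}\times Z^\ell)$, indexed by integers, such that
\[ \ff^{\G}_{g,\mm,\ell}=\sum_{-\ell/2\,\le\,j\,\le\,3g-3+|\mm|+\ell}c_j\,Y^j. \]
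\end{thm}

For $\ell=0$, the class $\ff^\G_{g,\mm,0}$ is thus a polynomial in $X$ whose degree is at most its codimension $3g-3+|\mm|$. Integrating it against $\prod\psi_i^{b_i}$, with $\sum b_i=n-|\mm|$, gives the theorems of~\cite{nmsp3,lei2} with the same degree bound. Our proof uses neither those theorems nor MSP fields.

\subsection{Generation in low degree}

The next theorem bounds the initial data needed to determine all Gromov-Witten cycles.

\begin{thm}\label{thm:gen}
Every cycle $\mathsf C_{g,\ell,d}(H^{m_1},\dots,H^{m_n})$ is a $\Q$-linear combination of classes $\xi_{\Gamma*}(\prod_v\alpha_v)$. Here each $\alpha_v$ is a tautological class on the moduli space of curves at $v$, possibly multiplied by a Gromov-Witten cycle $\mathsf C_{g_v,\ell_v,d_v}$ with
\[ d_v=0\qquad\text{or}\qquad kd_v\le 2g_v-2+\ell_v. \]
In particular:
\begin{enumerate}
\item For fixed $g,n$, the images of the classes $[\Mb_{g,n}(Z,d)]^{\vir}$, $d\ge0$, span a finite-dimensional subspace of $\CH_n(\Mb_{g,n}\times Z^n)$.
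\item If $2g-2+\ell<k$, then for every $d$ the cycle $\mathsf C_{g,\ell,d}$ is a polynomial in tautological classes, hyperplane classes, and diagonals.
\end{enumerate}
\end{thm}

For $\ell=0$, the range $d\le(2g-2)/k$ agrees with the number of invariants left undetermined by the conifold and orbifold conditions of~\cite{hkq}. Fan-Lee~\cite{fl} obtained this range for the numerical invariants of the quintic by localization. In genus zero we get a closed formula. Let $\delta\in\CH_3(Z^3)$ be the image of the small diagonal under $\pi^{\otimes3}$.

\begin{thm}\label{thm:diag}
In $\CH_3(Z^3)[[q]]$, we have
\[ \sum_{d\ge0}Q^d\,\pi^{\otimes3}\ev_*[\Mb_{0,3}(Z,d)]^{\vir}=I_0(q)\,\delta. \]
\end{thm}

For $Z_6$ we have $I_0=1+360Q+249480Q^2+\cdots$, and for the quintic $I_0=1+120Q+21000Q^2+\cdots$. On a general quintic the lines are disjoint, and the lines and conics are infinitesimally rigid~\cite{katz}. Write $\bar C=C-\frac{\deg C}5H^2$. The double covers of a line $C$ contribute $\frac18(2\bar C)^3$, so
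\[ \sum_{\text{lines}}\bar C\times\bar C\times\bar C=120\,\delta,\qquad\sum_{\text{conics}}\bar C\times\bar C\times\bar C=20880\,\delta. \]
The first identity is the primitive part of Voisin's decomposition~\cite{voisin}.

\begin{rmk}
For $k=8,10$, the covering involution of $Z$ acts by $-1$ on the primitive motive. Cycles with $\ell$ odd then vanish, so Theorem~\ref{thm:diag} has content only for $k=5,6$. We prove no nonvanishing statements. In particular, we do not decide whether $\delta\ne0$ for $k=5,6$, or whether the generators of positive degree in Theorem~\ref{thm:gen} are needed.
\end{rmk}

\subsection{Anomaly equation}

Put $\mathbf P_{g,\mm,\ell}=(p_kY)^{g-1}\Omega^Z_{g,\ell}(\varphi_{m_1},\dots,\varphi_{m_n})$. The polynomial structure and the first anomaly equation of Yamaguchi-Yau also lift to cycles.

\begin{thm}\label{thm:hae}
The series $\mathbf P_{g,\mm,\ell}$ has a canonical expression as a polynomial in $A,B,B_2,B_3,Y^{\pm1}$ with coefficients in the Chow group. If no $m_i$ equals $2$, then
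\[ -\partial_A\mathbf P_{g,\mm,\ell}=\sum_{\Gamma}\frac1{|\Aut\Gamma|}\,\xi_{\Gamma*}\prod_v\mathbf P_{g_v,\mm_v,\ell_v}, \]
where $\Gamma$ runs over stable graphs with one edge, and both half-edges carry $\varphi_1$.
\end{thm}

\subsection{Outline}

\begin{itemize}
\item In \S2, we realize $Z$ as a torus-fixed component of two smooth targets $V_1$ and $V_k$, and prove a graph sum formula for each in the Chow group.
\item In \S3, we prove Theorem~\ref{thm:main}. The target $V_1$ gives the upper bound on $j$, and $V_k$ gives the lower bound.
\item In \S4, we prove Theorems~\ref{thm:gen} and~\ref{thm:diag}.
\item In \S5, we prove Theorem~\ref{thm:hae}.
\end{itemize}

Several ideas are borrowed. A torus of large rank with weights at roots of unity, the factorization through $R^{\bA}$, and the inductive degree count come from Chang-Guo-Li~\cite{nmsp2,nmsp3}. Indeed, $V_1$ has the same genus zero theory as MSP fields. Localization on the smooth total space of a degenerating family of hypersurfaces was used by Gu\'er\'e~\cite{guere}. The target $V_k$ is suggested by Kn\"orrer periodicity. The passage from localization to an $R$-matrix is Givental's~\cite{giv1}, and Lemma~\ref{lem:univ} is a spreading argument of the kind introduced by Voisin.

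\subsection{Conventions}

\begin{itemize}
\item Chow groups have rational coefficients, extended to $\C$ in the proofs. We abbreviate $(\varphi_{m_1},\dots,\varphi_{m_n})$ to $\varphi_\mm$, and similarly for other insertions.
\item $N\ge7$ is a prime. Once $N$ is fixed, we only consider $(g,n,\ell)$ with $3g-3+n+\ell\le N-7$. The vertices of a stable graph stay in this range and have fewer than $N$ markings. Terms of order $z^{N-3}$ in an $R$-matrix never contribute.
\item $[\,\cdot\,]_+$ is the part of a Laurent series with nonnegative powers of $z$.
\end{itemize}

\section{The auxiliary theories}

\subsection{Graph sums and universal cycles}

Let $\sH$ be a vector space with a nondegenerate symmetric pairing $\eta$. A \emph{system} on $\sH$ is a collection of $S_n\times S_\ell$-equivariant multilinear maps
\[ \Omega_{g,\ell}\colon\sH^{\otimes n}\to\CH_*(\Mb_{g,n+\ell}\times Z^\ell), \]
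with scalars extended as needed. No gluing axiom is imposed.

An invertible series $R(z)\colon\sH\to\sH'$ is \emph{symplectic} if $R(-z)^*R(z)=1$. It defines a system $R\Omega$ on $\sH'$ by the usual sum over stable graphs. The vertices carry $\Omega$, the ordinary legs carry $R(\psi)^{-1}$, the primitive legs are undecorated, and the edges carry
\[ E_R(\psi,\psi')=\frac{\eta^{-1}-(R(\psi)^{-1}\otimes R(\psi')^{-1})\,\eta'^{-1}}{\psi+\psi'}. \]
There is no translation. As in~\cite[\S2]{ppz}, we have $(R_1R_2)\Omega=R_1(R_2\Omega)$. This follows by expanding each edge with $E_{R_1R_2}=E_{R_2}+(R_2^{-1}\otimes R_2^{-1})E_{R_1}$, so it holds in Chow groups. In this notation,
\[ \ff^\G_{g,\mm,\ell}=(p_kY)^{g-1}(R^{\bA,\G}\Omega^Z)_{g,\ell}(\varphi_\mm). \]

Call a class on $Z$ or $Z^2$ \emph{universal} if it is restricted from the family of all quasi-smooth hypersurfaces of degree $k$, or from the fiber square of that family. Classes built from virtual cycles are universal, since virtual cycles exist in families.

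\begin{lem}\label{lem:univ}
Universal classes on $Z$, and universal classes of dimension at most $2$ on $Z^2$, are polynomials in the hyperplane classes. In particular, $\pi$ annihilates them.
\end{lem}

\begin{proof}
Let $W\subset\P(\ba)$ be the complement of the orbifold points. Forms of degree $k$ have no base points and separate the points of $W$. Indeed, where a coordinate $x_i$ of weight one is nonzero, we can use the monomials $x_i^{k-a_j}x_j$. The only remaining locus is a curve in $\P(1^3,2,5)$, where we use $x_4^5$ and $x_5^2$.

Let $\mathscr Z=\{(x,F):x\in W,\ F(x)=0\}$, where $F$ runs over all forms of degree $k$. Then $\mathscr Z$ is a vector bundle over $W$, and the complement of the diagonal in its fiber square is a vector bundle over $W^2\setminus\Delta_W$. Universal classes extend to these spaces by taking closures. The Chow rings of $W$ and $W^2$ are generated by hyperplane classes. Hence a universal class on $Z$ is a polynomial in $H$, and one on $Z^2$ is a polynomial in $H_1,H_2$ plus a combination of the classes $\Delta_*H^j$. In dimension at most $2$ we have $j\ge1$. By the excess intersection formula, $\Delta_*(kH)=[\Delta_W]|_{Z^2}$, which is a polynomial in $H_1,H_2$.
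\end{proof}

\subsection{The targets}

For $b\in\{1,k\}$, define
\[ V=V_b=\Bigl\{F(x)+\sum_{\alpha=1}^Nu_\alpha^{k/b}v_\alpha=0\Bigr\}\subset\P(\ba,b^N)\times\A^N, \]
where $[x:u]$ are the homogeneous coordinates and $v$ the affine ones. If $u\ne0$, some derivative in $v$ is nonzero, and if $u=0$, then $dF\ne0$. So $V$ is a smooth Deligne-Mumford stack of dimension $2N+3$. It is proper over $\A^N$, and $c_1(V)=bNp$, where $p$ is the hyperplane class.

Let $T=(\C^\times)^N$ scale $u$ and $v$ so that the divisors of $x_i$, $u_\alpha$, $v_\alpha$ have equivariant classes $a_ip$, $b(p-t_\alpha)$, $kt_\alpha$. The fixed locus consists of $Z=\{u=v=0\}$ and of $N$ coordinate points $\pt_\alpha\cong B\mu_b$, with $p|_{\pt_\alpha}=t_\alpha$. A complete one-dimensional orbit closure lies in $\{v=0\}$. It joins some $\pt_\alpha$ either to a point of $Z$ or to another $\pt_\beta$.

We use Gromov-Witten theory of stacks in Chow groups~\cite{agv} and virtual localization~\cite{gp,ckl}. After localizing, we set $t_\alpha=\zeta^\alpha t$, where $\zeta=e^{2\pi i/N}$. This is allowed because each inverted weight is a nonzero rational combination of at most four of the $t_\alpha$, and so remains nonzero. Symmetric polynomials in the $t_\alpha$ become polynomials in $t^N$.

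The closed substack $\{u=0\}$ is $Z\times\A^N$. Its complement, and each of the $b-1$ twisted sectors, is an iterated affine bundle over $\P(b^N)$. Thus the even equivariant Chen-Ruan cohomology has a basis consisting of $p^j$ for $0\le j\le N+3$ on the untwisted sector and $p^j$ for $0\le j<N$ on each twisted sector. Let $\bH$ be its $\C[t^N]$-span. Let $\bH_c\subset\bH$ be the span of the compactly supported classes
\[ p^j[v=0]\quad(j\le3,\text{ untwisted sector}),\qquad p^j[x=v=0]\quad(j<N,\text{ every sector}). \]
The lattices $\bH$ and $\bH_c$ are dual under $\int_V$. To see this, replace $p^{N+j}$ by $p^j[u=0]$ in the basis of $\bH$. The pairing matrix becomes block triangular, and its diagonal blocks are the Poincar\'e pairings of $Z$ and $\P(b^N)$.

Restriction to the fixed locus gives $\sH\coloneqq\bH\otimes\C(t)=\sH_Z\oplus\sH_{\pt}$. The normal bundle of $Z$ has Euler class $e=-(bk)^Nt^{2N}$, and we give $\sH$ the pairing $\eta=e\int_V$. We relate the Novikov variable $\sq$ of $V$ to $q$ by
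\[ \sq=(-(bt)^N)^b\,q. \]
All ages are integers. The theory is homogeneous when $\deg t=\deg z=1$ and $\deg\sq=bN$.

\begin{defn}
The system $\Omega^V$ on $\sH$ is
\[ \Omega^V_{g,\ell}(\gamma_1,\dots,\gamma_n)=e^{1-g}\sum_{d}\sq^d\sum_{\mathscr F}\pi^{\otimes\ell}(\st,\ev_{n+1},\dots,\ev_{n+\ell})_*\frac{\prod_i\ev_i^*\gamma_i\cap[\mathscr F]^{\vir}}{e_T(N^{\vir}_{\mathscr F})}. \]
Here $\mathscr F$ runs over the fixed components of $\Mb_{g,n+\ell}(V,d)$ on which the last $\ell$ markings map to $Z$.
\end{defn}

Define $S^V$ by $\eta(S^V(z)\gamma,\gamma')=\eta(\gamma,\gamma')+\langle\frac{\gamma}{z-\psi},\gamma'\rangle^V_{0,2}$, where correlators are also normalized by $e^{1-g}$. All the weights of $\P(\ba,b^N)$ divide $k$, so $\sO(k)$ is a convex line bundle pulled back from the coarse space. The mirror theorem for convex hypersurfaces in toric stacks~\cite[Corollary 28]{ccit}, applied equivariantly as in~\cite[\S2]{lei1}, gives $S^V(z)^*1=I^V$, where
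\begin{equation}\label{eq:IV}
I^V=\sum_{d\in\frac1b\Z_{\ge0}}\sq^d\,\frac{\prod_{m=1}^{kd}(kp+mz)\ \mathbf 1_{\langle-d\rangle}}{\prod_i\prod_{\substack{0<m\le a_id\\ m-a_id\in\Z}}(a_ip+mz)\ \prod_{m=1}^{bd}\bigl((bp+mz)^N-(bt)^N\bigr)}.
\end{equation}
There is no mirror map because $I^V=1+O(z^{-N})$.

Let $\nabla=p*{}-zD$, where $*$ is the quantum product of $V$. The ratio of the terms of degrees $d+1$ and $d$ in~\eqref{eq:IV} yields
\begin{equation}\label{eq:ode}
\Bigl(\nabla^4\prod_{m=0}^{b-1}\bigl((b\nabla+mz)^N-(bt)^N\bigr)-r\sq\prod_{i=1}^4(\nabla-\sigma_iz)\Bigr)1=0.
\end{equation}
The initial terms, with $0\le d<1$, are annihilated because $p^4(p^N-t^N)=0$ on the untwisted sector and $p^N=t^N$ on the twisted ones.

\subsection{Polynomiality of the auxiliary theories}

\begin{lem}\label{lem:poly}
Let $\gamma_1,\dots,\gamma_n\in\bH$.
\begin{enumerate}
\item The class $t^{N(2g-1+\ell)}\Omega^V_{g,\ell}(\gamma_1,\dots,\gamma_n)$ is a polynomial in $t^N$ and $\sq^{1/b}$.
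\item If $\ell>0$ or some $\gamma_i$ lies in $\bH_c$, the factor $t^{N(2g-2+\ell)}$ suffices.
\item The component of $\Omega^V_{g,\ell}(p^{m_1},\dots,p^{m_n})$ of dimension $n+\ell-|\mm|$ is a polynomial in $q$ of degree at most $(2g-2+\ell)/b$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Sigma\subset Z\times V$ be the closure of the set of points $([x],[x:u],v=0)$. It is complete and $T$-invariant. Its class restricts to $(kt)^N[\Delta_Z]$ on $Z\times Z$. On $Z\times\pt_\alpha$ it restricts to a universal class, which $\pi$ annihilates. By localization, $e^{g-1}(kt)^{N\ell}\Omega^V_{g,\ell}$ is therefore obtained from the equivariant virtual class by inserting the $\gamma_i$, inserting the correspondence $\Sigma$ at each primitive marking, pushing forward, and applying $\pi^{\otimes\ell}$.

The moduli space is proper over $\A^N$. If one insertion is supported over $v=0$, the pushforward exists without localization, so each coefficient in $\sq$ is a polynomial in $t^N$. In general, we can impose this support condition by multiplying by $[v=0]=(kt)^N$. The virtual dimension grows with $d$, while the equivariant Chow groups of $\Mb_{g,n+\ell}\times Z^\ell$ vanish above its dimension. So only finitely many $d$ contribute. This proves (1) and (2).

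The component in (3) is homogeneous of degree zero, and only integral $d$ occur. So it is a polynomial in $q$. As $q$ is a multiple of $\sq t^{-bN}$, the bound follows from (2) if $\ell>0$. If $\ell=0$, then (1) leaves only the case $bd=2g-1$, in which $g\ge1$. That coefficient is a multiple of the nonequivariant pushforward to $\Mb_{g,n}\times\A^N$, which can be computed over a general point of $\A^N$. There $V\to\A^N$ is smooth, so the virtual class is the relative one times the Euler class of $N$ copies of the dual Hodge bundle. This vanishes because $\lambda_g^2=0$.
\end{proof}

\subsection{The graph sum formula}

\begin{prop}\label{prop:loc}
There are a symplectic series $R(z)$ on $\sH$, equal to $1$ at $\sq=0$, and a system $\Omega^{\pt}$ of tautological classes on $\sH_{\pt}$, zero for $\ell>0$, with the following properties:
\begin{enumerate}
\item $\Omega^V=R(\Omega^Z\oplus\Omega^{\pt})$.
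\item $R^{-1}\nabla R=\mathsf A-zD$, where $\mathsf A$ is independent of $z$, preserves $\sH_Z$ and $\sH_{\pt}$, equals $p$ at $\sq=0$, and sends $\varphi_j$ to $\varphi_{j+1}$.
\item The $\sH_Z$-component of $R(z)^{-1}1$ is $\varphi_0+O(z^{N-3})$.
\end{enumerate}
\end{prop}

\begin{proof}
We follow Givental's argument and check that each step holds for cycles.

\emph{Step 1: decomposition of fixed maps.} Let $f$ be a $T$-fixed stable map. A component which survives stabilization is mapped to $V^T$. Call a connected component of $f^{-1}(V^T)$ a \emph{core} if it contains such a component. The rest of the curve consists of genus zero trees, attached to the cores along covers of one-dimensional orbits. They are of three kinds: \emph{tails} (attached once, unmarked), \emph{legs} (attached once, with one marking), and \emph{chains} (attached twice, unmarked). The cores, chains, and markings form a stable graph.

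No orbit has both ends on $Z$. So the path between the two special points of a leg or chain meets some $\pt_\alpha$, and the contribution of that tree is a sum of exterior products of classes at its two ends. Each class on $Z$ which arises in this way, or from a tail, is universal. By Lemma~\ref{lem:univ}, the sums over trees, including the factors which smooth the attaching nodes, are series
\[ \mathsf T(z)\in\sH[[z]],\qquad\mathsf L(z)\in\operatorname{End}(\sH)[[z]],\qquad\mathsf E(z,w)\in\sH^{\otimes2}[[z,w]] \]
in the descendant classes of the cores. We include in $\mathsf L$ the identity, for a marking which lies on a core. The same lemma shows that a primitive marking contributes only when it lies on a core.

The cores carry the theory of $V^T$ twisted by its normal bundle, with any number of insertions $\mathsf T(\psi)$. Write $\dl\cdots\dr$ for its genus zero correlators with these insertions. The cores over the $\pt_\alpha$ define $\Omega^{\pt}$. They are tautological by the formulas of Mumford~\cite{mumford} and Chiodo~\cite{chiodo}, which hold in Chow groups.

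\emph{Step 2: the cores over $Z$.} The sum $\sum_\alpha t_\alpha^{-j}$ vanishes unless $N\mid j$. So the twisting class in degree $d$ is $e^{g-1}(-(bt)^N)^{-bd}$ plus terms of codimension at least $N$. Those terms act by zero, since they are pulled back from a moduli space with at most three markings, which has virtual dimension at most $3$. With our normalizations, the twisted theory is the ordinary theory of $Z$ with Novikov variable $q$.

Expand~\eqref{eq:IV} at $z=0$. Localizing the one-point function gives $\mathsf T(z)=z+[-zI^V(-z)]_+$. Moreover, $I^V|_Z$ equals $I$ up to terms of total degree at least $N$ in $H$ and $z$. Hence
\[ \mathsf T|_Z=(1-I_0)z+I_1H+(\text{terms of total degree}>N). \]
The virtual dimension of a core equals its number of special points, and fewer than $N$ of these are not tails. So the last terms do not contribute. The dilaton and divisor equations, which are identities of cycles, now show that the cores over $Z$ contribute exactly $\Omega^Z$.

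\emph{Step 3: passage to ancestors.} Define $S$ by $\eta(S(z)\gamma,\gamma')=\eta(\gamma,\gamma')+\dl\frac\gamma{z-\psi},\gamma'\dr$. It is block diagonal, and its $Z$-block is the fundamental solution of $Z$ at the mirror point. At a special point of a core, the descendant and ancestor classes differ by the divisor on which that point lies on a two-pointed genus zero part with tails~\cite{km}. Over $Z$, such a part gives a universal correspondence of dimension at most $2$. By Lemma~\ref{lem:univ} it is determined by its action on $\sH_Z$. So the usual rule holds in the Chow group: a descendant insertion $\gamma(z)$ becomes the ancestor insertion $[S(z)\gamma(z)]_+$. Let $\bar{\mathsf L}$ and $\bar{\mathsf E}$ be the results of applying this rule to $\mathsf L$ and to both factors of $\mathsf E$.

\emph{Step 4: legs and edges.} The string and WDVV equations give~\cite{giv1,giv2}
\begin{equation}\label{eq:two}
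\frac{\eta(\gamma,\gamma')}{z+w}+\Bigl\langle\!\Bigl\langle\frac\gamma{z-\psi},\frac{\gamma'}{w-\psi}\Bigr\rangle\!\Bigr\rangle=\frac{\eta(S(z)\gamma,S(w)\gamma')}{z+w},
\end{equation}
and the same identity for $V$. Taking a residue in $w$, we get for any series $\gamma'(z)$
\begin{equation}\label{eq:res}
\eta(\gamma,\gamma'(-z))+\Bigl\langle\!\Bigl\langle\frac\gamma{z-\psi},\gamma'(\psi)\Bigr\rangle\!\Bigr\rangle=\eta\bigl(S(z)\gamma,[S\gamma']_+(-z)\bigr).
\end{equation}
Now localize $\eta(S^V(z)\gamma,\gamma')$. The first marking lies either on a cover of an orbit or on a component mapped to $V^T$. These two cases give the two terms on the left of~\eqref{eq:res}, with $\mathsf L\gamma'$ in place of $\gamma'$. Thus $S^V=RS$, where $R(z)=\bar{\mathsf L}(-z)^*$. Since $S^V$ and $S$ are symplectic, so is $R$, and $\bar{\mathsf L}=R^{-1}$.

Localize the two-point descendant function in the same way at both markings. Using~\eqref{eq:two} and~\eqref{eq:res}, we find
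\[ \frac{\eta(S^V(z)\gamma,S^V(w)\gamma')-\eta(S(z)\gamma,S(w)\gamma')}{z+w}=\eta^{\otimes2}\bigl(S(z)\gamma\otimes S(w)\gamma',\ \bar{\mathsf E}(-z,-w)\bigr). \]
This says that $\bar{\mathsf E}=E_R$, which proves (1).

The quantum differential equation $zDS^V=(p*)S^V-S^Vp$ gives
\[ \mathsf A\coloneqq R^{-1}(p*)R-zR^{-1}DR=(zDS+Sp)S^{-1}. \]
The first expression has only nonnegative powers of $z$. The second has only nonpositive powers and is block diagonal. Its $Z$-block is quantum multiplication by $I_{11}H$. This proves (2). Finally, $R(-z)^{-1}1=(S(z)^*)^{-1}I^V$. On $\sH_Z$, the operator $S^*$ preserves total degree and sends $\varphi_0$ to $I$. This proves (3).
\end{proof}

\section{The Feynman rule}

\subsection{Factorization of the graph sum}

Put $\Omega^{\bA}=R^{\bA}\Omega^Z$ and $\widehat R=R\circ((R^{\bA})^{-1}\oplus1)$. Then
\begin{equation}\label{eq:fact}
\Omega^V=\widehat R\,(\Omega^{\bA}\oplus\Omega^{\pt}).
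\end{equation}
Let $\widehat\nabla=\widehat R^{-1}\nabla\widehat R$. On $\sH_Z$ it is given by
\begin{equation}\label{eq:conn}
\begin{aligned}
\widehat\nabla\varphi_0&=\varphi_1,&\widehat\nabla\varphi_2&=\varphi_3+zX\varphi_2-z^2r_0X\varphi_1,\\
\widehat\nabla\varphi_1&=\varphi_2,&\widehat\nabla\varphi_3&=zX\varphi_3-z^4r_1X\varphi_0.
\end{aligned}
\end{equation}
This is the matrix computed in~\cite[\S3.1]{lei2}, with $z$ replaced by $-z$. It follows from Proposition~\ref{prop:loc}(2), the Picard-Fuchs equation, and the relation~\cite{yy}
\[ D^2I_{11}/I_{11}=2B^2-2AB-4B_2-X(A+2B+r_0). \]
The $\sH_Z$-component of $\widehat R^{-1}1$ is still $\varphi_0+O(z^{N-3})$. From now on we work modulo $z^{N-3}$.

\subsection{The bound at the conifold point}

In this subsection $b=1$ and $t=1$, so $\sq=-q$. We first put the point vertices in Givental's normal form; compare~\cite{giv1,janda}.

\begin{lem}\label{lem:point}
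After multiplying $R$ on the right by a $q$-independent diagonal symplectic series $1+O(z)$ on $\sH_{\pt}$, statements (1)--(3) of Proposition~\ref{prop:loc} hold with the following $\Omega^{\pt}$. Write the $\pt_\alpha$-component of $R^{-1}1$ as $(1+\sum_{m\ge1}\rho_mz^m)e_\alpha$, with $e_\alpha$ independent of $z$. Then
\[ \Omega^{\pt}_{g,0}(e_\alpha,\dots,e_\alpha)=\eta(e_\alpha,e_\alpha)^{1-g}\sum_{j\ge0}\frac1{j!}\,\pr_*\prod_{i=1}^j\Bigl(-\sum_{m\ge1}\rho_m\psi_{n+i}^{m+1}\Bigr), \]
where $\pr$ forgets the last $j$ markings.
\end{lem}

\begin{proof}
Mumford's formula writes the Hodge class at $\pt_\alpha$ as a graph sum for the untwisted theory of a point. Its legs are $\Delta(\psi)^{-1}$, its edges are $E_\Delta$, and its tails are $\psi(1-\Delta(\psi)^{-1})$, for a constant scalar symplectic series $\Delta$. Substitute this into Step 1 above, and absorb the new unstable trees and chains into $\mathsf T$, $\mathsf L$, and $\mathsf E$. The identity
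\[ \frac1{z-\psi}+\frac{1-\Delta(-z)^{-1}\Delta(\psi)^{-1}}{-z+\psi}=\frac{\Delta(z)\Delta(\psi)^{-1}}{z-\psi} \]
shows that the genus zero localization formulas of Steps 2 and 4 hold for the new data, with $S^V\Delta$ in place of $S^V$. We obtain (1)--(3) with untwisted point cores. At such a core, $S=e^{\tau/z}$ for some series $\tau$, and $[S(z)(\mathsf T(z)-z)]_+=-zR^{-1}1$.

By the string equation, the class $\sum_j\frac1{j!}\pr_*\prod_i\mathsf T(\psi_{n+i})$ is unchanged when $\mathsf T-z$ is replaced by $[e^{\tau/z}(\mathsf T-z)]_+$. The dilaton equation then removes the linear term and gives the stated formula.
\end{proof}

Put $\ep=1/N$, $\K=\C[Y^{\pm\ep}]$, and $L_\alpha=\zeta^\alpha Y^{-\ep}$. We will use repeatedly that
\begin{equation}\label{eq:DY}
DY^c=c(Y-1)Y^c.
\end{equation}

\begin{lem}\label{lem:wkb}
The operator $\mathsf A$ acts on $\pt_\alpha$ by $L_\alpha$, and $e_\alpha=Y^{(1+3\ep)/2}\mathbf 1_\alpha$. The coefficient $\rho_m$ lies in $\K$ and has degree at most $m(1+\ep)$ in $Y$.
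\end{lem}

\begin{proof}
Let $L$ be the eigenvalue of $\mathsf A$ on $\pt_\alpha$. By~\eqref{eq:ode}, the $\pt_\alpha$-component of $R^{-1}1$ is annihilated by
\[ \widehat\nabla^{N+4}-Y^{-1}\widehat\nabla^4+rq\Bigl(\prod_i(\widehat\nabla-\sigma_iz)-\widehat\nabla^4\Bigr),\qquad\widehat\nabla=L-zD. \]
The coefficient of $z^0$ gives $L^N=Y^{-1}$, so $L=L_\alpha$. Since $\sum\sigma_i=2$, the coefficient of $z^1$ is the operator
\[ -NL^{N+3}\Bigl(D+\frac{N+3}2\,\frac{DL}L\Bigr). \]
This determines $e_\alpha$. It also shows that a solution is unique up to a $q$-independent series in $z$.

It is therefore enough to find one solution with $\rho_m\in L^{-m}\C[Y]_{\le m}$. Suppose that $\rho_0=1,\rho_1,\dots,\rho_{m-1}$ have this form. By~\eqref{eq:DY} and $rq=L^N(Y-1)$, the coefficient of $z^{m+1}$ reads
\[ D\rho_m=L^{-m}(Y-1)\sum_{j=0}^mh_jY^j \]
for constants $h_j$. It is solved by $\rho_m=L^{-m}\sum_jh_jY^j/(j+m\ep)$.
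\end{proof}

Assign weights by
\[ \wt Y=1,\qquad\wt z=\wt w=-1-\ep,\qquad\wt\varphi_j=-j\ep,\qquad\wt e_\alpha=0. \]
The weight of a tensor with coefficients in $\K[[z,w]]$ is the supremum of the weights of its monomials. In particular, $q=(1-Y^{-1})/r$ has weight $0$. By~\eqref{eq:conn},~\eqref{eq:DY}, and Lemma~\ref{lem:wkb}, the operator $\widehat\nabla$ lowers weights by at least $\ep$, and $\widehat R^{-1}1$ has weight at most $0$. Hence
\begin{equation}\label{eq:leg}
\wt\bigl(\widehat R^{-1}\nabla^j1\bigr)\le-j\ep\qquad(j\ge0).
\end{equation}

\begin{lem}\label{lem:edge}
The bivector $E_{\widehat R}(z,w)$ has coefficients in $\K$ and weight at most $-2\ep$.
\end{lem}

\begin{proof}
In the basis $\varphi_j,e_\alpha$, the tensor $\eta^{-1}$ has weight $-1-3\ep$. It suffices to prove the same bound for $(\widehat R(z)^{-1}\otimes\widehat R(w)^{-1})\eta^{-1}$, since division by $z+w$ adds $1+\ep$.

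In the basis $p^j$, the tensor $\eta^{-1}$ is a constant multiple of
\[ \sum_{i+j=N+3}p^i\otimes p^j-\sum_{i+j=3}p^i\otimes p^j. \]
By homogeneity, $\nabla^j1=p^j$ for $j<N$. For $i\le3$, the difference $\nabla^{N+i}1-p^{N+i}$ is $q$ times a form of degree $i$ in $p$ and $z$. So we can write
\[ \eta^{-1}=c\sum_{i+j=N+3}\nabla_z^i1\otimes\nabla_w^j1+\sum_{i+j\le3}K_{ij}\,\nabla_z^i1\otimes\nabla_w^j1, \]
where $c$ is constant and $K_{ij}\in\C[q,z,w]$ is homogeneous of degree $3-i-j$ in $z,w$.

Apply $\widehat R^{-1}\otimes\widehat R^{-1}$. By~\eqref{eq:leg}, the terms with $i+j=N+3$ or $i+j<3$ have weight at most $-1-3\ep$. To find $K_{i,3-i}$, set $z=w=0$ and project to $\sH_Z^{\otimes2}$. The first sum vanishes because $\mathsf A^4=0$ on $\sH_Z$. As $\widehat R(0)$ is an isometry, we get $K_{i,3-i}=(p_kY)^{-1}$. So these terms satisfy the bound as well.
\end{proof}

Say that a class on $\Mb_{g,n+\ell}\times Z^\ell$ with coefficients in $\K$ has \emph{type} $\mu$ if, for each $c$, its component of codimension $c+3\ell/2$ has degree in $Y$ at most
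\begin{equation}\label{eq:type}
(1+\ep)c-(1+3\ep)(g-1+\ell/2)+\mu.
\end{equation}
A factor of $\psi$ raises $c$ by one. An edge raises both $c$ and $g-1$ by one, relative to their sums over the vertices, and so changes~\eqref{eq:type} by $-2\ep$. This proves the following counting rule.

\begin{lem}\label{lem:count}
Suppose that each vertex of a graph, evaluated on basis vectors $\gamma_i$, has type $\sum\wt\gamma_i$. Suppose that the edges have weight at most $-2\ep$ and the legs have weights at most $\mu_i$. Then the contribution of the graph has type $\sum\mu_i$.\qed
\end{lem}

\begin{prop}\label{prop:upper}
The series $\Omega^{\bA}_{g,\ell}(\varphi_\mm)$ is a Laurent polynomial in $Y$ of degree at most $2g-2+\ell+|\mm|$, with coefficients in the rational Chow group.
\end{prop}

\begin{proof}
This class has pure dimension $n+\ell-|\mm|$, which corresponds to $c=3(g-1+\ell/2)+|\mm|$. For this $c$ and $\mu=-|\mm|\ep$, the quantity~\eqref{eq:type} is exactly $2g-2+\ell+|\mm|$. We show that the class has type $-|\mm|\ep$, by induction on $(3g-3+n+\ell,|\mm|)$ in lexicographic order.

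First suppose that $2g-2+\ell+|\mm|<0$. Then $g=0$ and $\ell+|\mm|\le1$. If $\ell=0$, the class vanishes for dimension reasons. If $\ell=1$, it is a multiple of the fundamental class and lies in the image of $\pi$, so again it vanishes.

Otherwise, evaluate~\eqref{eq:fact} on $p^{m_1},\dots,p^{m_n}$ and take the component of dimension $n+\ell-|\mm|$. By Lemma~\ref{lem:poly}, the left side is a polynomial in $q$, so it has degree at most $0$ in $Y$. On the right, the $\sH_Z$-component of the $i$-th leg is $\widehat\nabla^{m_i}\varphi_0$, which is $\varphi_{m_i}$ plus terms with smaller index. So the right side is $\Omega^{\bA}_{g,\ell}(\varphi_\mm)$ plus terms whose $\Omega^{\bA}$-vertices come earlier in the induction. The point vertices have type $0$ by Lemmas~\ref{lem:point} and~\ref{lem:wkb}. By~\eqref{eq:leg} and Lemmas~\ref{lem:edge} and~\ref{lem:count}, all the other terms have type $-|\mm|\ep$. This completes the induction.

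We have written the series as a Laurent polynomial in $Y^{1/N}$ for every large prime $N$. Distinct powers of $Y$ are linearly independent power series in $q$, so two different primes show that only integer powers occur. The coefficients are rational because the series is.
\end{proof}

\subsection{The bound at the orbifold point}

In this subsection $b=k$. Put $s=\sq^{1/k}$, and let $\sO$ be the localization of $\C(s)[t^N]$ at $t^N=0$. It is a discrete valuation ring preserved by $D=\frac sk\partial_s$, and $q$ has valuation $-k$. A rational function of $q$ lies in $\sO$ exactly when it is bounded as $q\to\infty$. We extend scalars in $\bH$ and $\bH_c$ to $\sO$. They keep a $\Z/N$-grading.

Here we will not analyze the point vertices. Instead we split them off by a transformation which is regular at $t=0$. Let $\mathscr E$ be the $\sO$-algebra generated by the operators $D^j(p*)$, $j\ge0$. These are self-adjoint, and they preserve $\bH$ because the evaluation maps are proper. So $\mathscr E$ is closed under adjoints and preserves both $\bH$ and $\bH_c$. Let
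\[ \sP(z)=\widehat R\,\pr_Z\widehat R^{-1}=\sum_j\sP_jz^j, \]
where $\pr_Z$ is the projection onto $\sH_Z$.

\begin{lem}\label{lem:split}
All $\sP_j$ lie in $\mathscr E$. There is a homogeneous symplectic series $U\in1+z\mathscr E[[z]]$ with $\sP=U\sP_0U^{-1}$.
\end{lem}

\begin{proof}
By Proposition~\ref{prop:loc}(2), $\sP_0$ is the projector onto the generalized kernel of $p*$. Setting $z=0$ in~\eqref{eq:ode} gives $(p*)^4h(p*)=0$, where
\[ h(x)=\bigl((kx)^N-(kt)^N\bigr)^k-r\sq. \]
The element $h(0)$ is a unit of $\sO$, and $x^4$ divides $h(x)-h(0)$. Hence $\sP_0=h(p*)/h(0)\in\mathscr E$. On the kernel of $\sP_0$, the operator $p*$ has an inverse in $\sO[p*]$.

Decompose $\sP_j$ into blocks with respect to $\sP_0$. The equation $\sP^2=\sP$ expresses its diagonal blocks through the $\sP_i$ with $i<j$. Since $\sP$ commutes with $\nabla$, we also have $[p*,\sP_j]=D\sP_{j-1}$. The operator $p*$ is nilpotent on one summand and invertible on the other, so this equation determines the off-diagonal blocks by a finite geometric series. By induction, $\sP_j\in\mathscr E$.

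Now use the classical intertwiner of two projections~\cite[I.4.6]{kato}:
\[ U=\bigl(\sP\sP_0+(1-\sP)(1-\sP_0)\bigr)\bigl(1-(\sP-\sP_0)^2\bigr)^{-1/2}. \]
Its inverse is obtained by exchanging $\sP$ and $\sP_0$. As $\sP(-z)^*=\sP(z)$, it is symplectic.
\end{proof}

The series $U^{-1}\widehat R$ maps $\sH_Z$ to the image of $\sP_0$ and $\sH_{\pt}$ to its kernel. Let $G$ be its restriction to $\sH_Z$, and let $\Theta$ be the restriction of $U^{-1}\Omega^V$ to the image of $\sP_0$. No edge of $U^{-1}\widehat R$ joins the two blocks. So~\eqref{eq:fact} gives
\begin{equation}\label{eq:theta}
\Theta=G\,\Omega^{\bA}\qquad\text{whenever }n+\ell>0.
\end{equation}
Put $\phi_j=G(0)\varphi_j=(p*)^j\sP_01\in\bH$.

\begin{lem}\label{lem:G}
In the bases $\varphi_j$ and $\phi_j$, the coefficients of $G$ and $G^{-1}$ lie in $\sO$. The coefficient of $z^m$ lowers the index $j$ by $m$.
\end{lem}

\begin{proof}
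The lattice $\bM=\sP_0\bH$ has rank four and is $\Z/N$-graded. It contains $\phi_0,\dots,\phi_3$, which have distinct degrees. So $\bM=\bigoplus_j\bM_j$, where $\bM_j=\sO\,t^{-N\nu_j}\phi_j$ for integers $\nu_j$. Since $p*$ preserves $\bM$, we have $\nu_0\le\nu_1\le\nu_2\le\nu_3$.

The operator $\nabla'=U^{-1}\nabla U$ preserves $\bM[[z]]$, commutes with $t$, and equals $p*$ at $z=0$. For $1\le m<N-3$, its coefficient of $z^m$ maps $\bM_j$ to $\bM_{j+1-m}$, which is zero if the index is negative. As $\nu_{j+1-m}\le\nu_j$, it follows that $\nabla'$ preserves the $\sO[z]$-span of the $\phi_j$.

We have $G\varphi_0=\sP_0U^{-1}1$, which equals $\phi_0$ by the grading. We also have $G\widehat\nabla=\nabla'G$. By~\eqref{eq:conn}, the vectors $\widehat\nabla^j\varphi_0$ with $j\le3$ form a basis of the $\sO[z]$-span of the $\varphi_j$. This proves the claims for $G$. Its matrix is unipotent, so they also hold for $G^{-1}$.
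\end{proof}

\begin{prop}\label{prop:lower}
As $q\to\infty$, we have $\Omega^{\bA}_{g,\ell}(\varphi_\mm)=O(q^{g-1+\ell/2})$.
\end{prop}

\begin{proof}
Put $\chi=g-1+\ell/2$, and suppose first that $n+\ell>0$. We begin by bounding $\Theta_{g,\ell}(\phi_\mm)$. Each coefficient of an edge in $U^{-1}\Omega^V$ has the form $(1\otimes a)\eta^{-1}$ with $a\in\mathscr E$. After multiplication by $t^{2N}$, it lies both in $\bH\otimes\bH_c$ and in $\bH_c\otimes\bH$.

In each graph, choose a spanning tree, rooted at a vertex with a primitive marking if there is one. Expand each edge of the tree so that the end farther from the root receives a vector in $\bH_c$. Then Lemma~\ref{lem:poly}(2) applies at every vertex, except at the root when $\ell=0$, where we use Lemma~\ref{lem:poly}(1). Thus $\Theta_{g,\ell}(\phi_\mm)$ has a pole in $t^N$ of order at most $2\chi$ if $\ell>0$, and at most $2\chi+1$ if $\ell=0$.

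By~\eqref{eq:theta} and Lemma~\ref{lem:G}, this class has pure dimension $n+\ell-|\mm|$. So it is homogeneous of degree zero in $s$ and $t$. The degree of a stable map modulo $\Z$ is determined by the sectors of its markings. Consequently, multiplying $s$ by a $k$-th root of unity, and the sectors by the corresponding characters, preserves $\Omega^V$ and $p*$. It then preserves $\sP$, $U$, and the $\phi_j$. So $\Theta_{g,\ell}(\phi_\mm)$ is a rational function of $q$, and its degree is at most
\[ \lfloor2\chi/k\rfloor\quad(\ell>0),\qquad\lfloor(2\chi+1)/k\rfloor\quad(\ell=0). \]
Both numbers are at most $\chi$. For $\chi>0$ this follows from $k\ge5$. For $\chi=-1,-\frac12,0$, the relevant number is $-1,-1,0$ respectively.

Now $\Omega^{\bA}=G^{-1}\Theta$. By Lemma~\ref{lem:G}, the legs of this graph sum are $O(1)$ and its edges are $O(Y^{-1})=O(q)$. The sum of the numbers $\chi_v$ and the number of edges is $\chi$. This proves the proposition for $n+\ell>0$.

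Finally, $R^{\bA}$ fixes $\varphi_0$. The dilaton equation at each vertex therefore gives $\pr_*(\psi_1\Omega^{\bA}_{g,0}(\varphi_0))=(2g-2)\Omega^{\bA}_{g,0}$, which settles the case $n=\ell=0$.
\end{proof}

\subsection{Choice of gauge}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $\G=0$, multiply the bounds of Propositions~\ref{prop:upper} and~\ref{prop:lower} by $Y^{g-1}$, and note that $Y$ has a simple zero at $q=\infty$.

In general, $R^{\bA,\G}\Omega^Z=M(\G)^{-1}\Omega^{\bA}$. The coefficient of $z^m$ in $M(\G)$ lowers indices by $m$ and is a polynomial in $Y$ of degree at most $m$. So $M(\G)$ does not raise weights, and the edges of this graph sum have weight at most $-2\ep$. Lemma~\ref{lem:count} gives the upper bound. The legs are $O(1)$ and the edges are $O(q)$ as $q\to\infty$, which gives the lower bound.
\end{proof}

\section{Generation in low degree}

\begin{proof}[Proof of Theorem~\ref{thm:gen}]
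We use induction on $d$. There is nothing to prove unless $d>0$ and $kd>2g-2+\ell$. Take $b=k$ and $t=1$. Evaluate Proposition~\ref{prop:loc}(1) on $p^{m_1},\dots,p^{m_n}$, and extract the coefficient of $q^d$ in dimension $n+\ell-|\mm|$. The left side vanishes by Lemma~\ref{lem:poly}(3).

At $q=0$ we have $R=1$, $I_0=1$, and $Q/q=1$. So the right side is $\mathsf C_{g,\ell,d}(H^{m_1},\dots,H^{m_n})$ plus a combination of glued products of tautological classes and Gromov-Witten cycles of degree less than $d$. Apply the inductive hypothesis to these cycles. Tautological classes pull back to tautological classes under gluing maps, so the result has the required form. A rational class in the complex span of rational classes also lies in their rational span.

For fixed $g,n,\ell$, the classes in the theorem span a finite-dimensional space, which gives (1). Under the hypothesis of (2), every vertex has $2g_v-2+\ell_v<k$, so only cycles of degree zero occur. They are supported on small diagonals and are polynomials in Hodge classes and Chern classes of $Z$.
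\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diag}]
Take $b=k$ and $(g,n,\ell)=(0,0,3)$. There is only one stable graph, and its legs are undecorated, so $\Omega^V_{0,3}=\Omega^Z_{0,3}$. By Lemma~\ref{lem:poly}(3), this is a polynomial in $q$ of degree at most $1/k$. It therefore equals its constant term $\delta$. Multiplying by $I_0$ gives the theorem.
\end{proof}

\section{Anomaly equation}

\begin{proof}[Proof of Theorem~\ref{thm:hae}]
We have $\Omega^Z=(R^{\bA})^{-1}\Omega^{\bA}$. By Theorem~\ref{thm:main}, the vertices of this graph sum are Laurent polynomials in $Y$. Its legs and edges are polynomials in $A,B,B_2,B_3,Y^{\pm1}$. This is the canonical expression, and in it we treat the generators as independent variables.

Let $\mathsf n$ send $\varphi_2$ to $\varphi_1$ and annihilate the other $\varphi_j$. Replacing $A$ by $A+a$ multiplies $(R^{\bA})^{-1}$ on the left by $1-az\mathsf n$. So it replaces $\Omega^Z$ by $(1-az\mathsf n)\Omega^Z$. In this last graph sum, the legs with $m_i\ne2$ are unchanged, and each edge carries $-a\,\varphi_1\otimes\varphi_1/(p_kY)$. The coefficient of $a$ is the stated equation.
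\end{proof}

\end{document}
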